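\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\ord{\operatorname{ord}}
\def\ls{\leqslant}
\def\gs{\geqslant}
\def\al{\alpha}
\def\ve{\varepsilon}
\def\da{\delta}
\def\la{\lambda}
\def\vp{\varphi}
\def\eq{\equiv}
\def\pmod#1{\ ({\rm mod}\ #1)}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Hilbert's Tenth Problem in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Z.-W. Sun showed that solvability in integers is undecidable for polynomial equations in 11 unknowns. The number 11 has since been lowered to 5, so the existence of integral points is undecidable for varieties of dimension four. We reach dimension three, with no sign condition on any unknown. We prove that no algorithm can tell whether a system of linear equations with coefficients in $\Z[z_1,z_2,z_3]$ becomes solvable over $\Z$ for some integers $z_1,z_2,z_3$. We also prove that the existence of a $\Z$-point is undecidable for quasi-projective schemes whose generic fibre is a smooth rational threefold. The case of a single polynomial equation in four integer unknowns is not settled here.
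\end{abstract}
\maketitle

\section{Introduction}

Hilbert's Tenth Problem (HTP) calls for a procedure that decides whether a given polynomial with integer coefficients has a zero in integers. Building on the work of Davis, Putnam and Robinson \cite{DPR}, Matiyasevich showed in 1970 that no such procedure exists. Let $\N=\{0,1,2,\ldots\}$. All quantified variables in this paper range over $\Z$.
\medskip

\noindent{\bf Matiyasevich's Theorem} (See \cite{M70}). {\it For each r.e. (recursively enumerable) set $\mathcal A\subseteq\N$, some polynomial $P$ with integer coefficients satisfies
$$a\in\mathcal A\iff\exists z_1\ldots\exists z_n[P(a,z_1,\ldots,z_n)=0]\qquad(a\in\N).$$}

Much effort has gone into making $n$ small. For unknowns in $\N$, Matiyasevich and Robinson \cite{MR} reached 13, and Matiyasevich reached 9 (see Jones \cite{J82}). For unknowns in $\Z$, Tung \cite{T85} obtained 27, and Sun \cite{S21} obtained 11. Sun's main theorem uses nine integer unknowns with a side condition $z_9\gs0$, or ten with a side condition $z_{10}\ne0$. In 2026 Sun \cite{S26a} lowered the bounds to 8 over $\N$ and 9 over $\Z$. The best result over $\Z$ known to us is the following one, which we know only from the report in \cite{S26b}.
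\medskip

\noindent{\bf The 5 Unknowns Theorem} (Sun and Xie). {\it Solvability in integers is undecidable for polynomial equations in five unknowns.}
\medskip

One equation in $n$ unknowns defines a variety of dimension $n-1$. So the 11 unknowns theorem concerns integral points in dimension ten, and the 5 unknowns theorem concerns dimension four. In this paper we go down to dimension three. Our first theorem has three unknowns $z_1,z_2,z_3$, and the only condition on them is that a linear system be solvable.

\begin{theorem}\label{Th1.1}
Let $\mathcal A\subseteq\N$ be an r.e. set. There is an algorithm which attaches to each $a\in\N$ polynomials $Q_{ij},R_i\in\Z[z_1,z_2,z_3]$ $(1\ls i\ls m,\ 1\ls j\ls n)$ such that
\begin{equation}\label{1.1}
a\in\mathcal A\iff\exists z_1\exists z_2\exists z_3\Big[\text{the system }\sum_{j=1}^nQ_{ij}x_j=R_i\ (1\ls i\ls m)\text{ is solvable over }\Z\Big].
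\end{equation}
The numbers $m,n$ and the degrees of the polynomials are bounded independently of $a$.
\end{theorem}

Taking $\mathcal A$ nonrecursive, we obtain the following consequence.

\begin{corollary}\label{Cor1.2}
{\rm (i)} Solvability in integers is undecidable for systems of polynomial equations that are jointly linear in all but three of their unknowns.

{\rm (ii)} No algorithm decides, for given $Q_1,\ldots,Q_m,R_1,\ldots,R_n\in\Z[z_1,z_2,z_3]$, whether
$$\exists z_1\exists z_2\exists z_3\,[\gcd(Q_1,\ldots,Q_m)=\gcd(R_1,\ldots,R_n)\ne0].$$
\end{corollary}

\begin{remark}
The 5 unknowns theorem gives part (i) with five in place of three. With one in place of three the problem is decidable. Indeed, a linear system is tested by comparing gcds of minors, and the gcd of the values of several polynomials in one variable is the absolute value of one polynomial times a computable periodic function. So the least possible number in part (i) is $2$ or $3$.
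\end{remark}

Our second theorem is the geometric form of the result.

\begin{theorem}\label{Th1.4}
Let $\mathcal A\subseteq\N$ be an r.e. set. There is an algorithm which attaches to each $a\in\N$ a quasi-projective scheme $\mathcal X_a$ over $\Z$, whose generic fibre is a smooth rational threefold, such that
$$a\in\mathcal A\iff\mathcal X_a(\Z)\ne\emptyset.$$
In particular, the existence of integral points on threefolds over $\Z$ is undecidable.
\end{theorem}

\begin{remark}
We point out what is not proved. One would most like to have a single equation in four integer unknowns, or even in three (cf. \cite{MR} and \cite[Section 1]{S21}). Our gcd conditions do not define an affine variety, and we have not been able to remove them. Also, the coefficients in (\ref{1.1}) are computable functions of $a$, whereas in \cite{S21} they are polynomials in $a$. Finally, the algorithms use one constant $C$, depending only on $\mathcal A$, whose existence comes from a compactness argument.
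\end{remark}

Here is the idea of the proof. The three dimensions are a rational number $t$ and two Pell equations, whose solutions have indices $e$ and $n$. The numbers $\gcd(e,n-iC!)$, $i=1,2,\ldots$, supply as many hidden integers as we wish, and $t$ is forced to be a product of powers of Lucas numbers whose indices are multiples of them. Congruences on $t$ impose linear relations among the hidden integers. A $p$-adic deformation of the second Pell equation imposes one exponential relation. After that, quadratic equations can be read from Taylor expansions of $t$. The use of Pell equations with congruent parameters goes back to Matiyasevich and Robinson \cite{M70,MR}.

Let $T_n,S_n\in\Z[X]$ $(n\in\Z)$ be the Chebyshev polynomials given by
$$(X+\sqrt{X^2-1})^n=T_n(X)+S_n(X)\sqrt{X^2-1}.$$
For $|B|\gs2$, the integer solutions of $X^2-(B^2-1)Y^2=1$ are $\pm(T_n(B),S_n(B))$. For an odd prime $\ell$, let $\Psi_\ell\in\Z[X]$ have positive leading coefficient and satisfy $T_\ell-1=(X-1)\Psi_\ell^2$. With an integer $K>13$ to be chosen later, put
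$$\al=(2+\sqrt3)^{2K}=A+\sqrt D,\qquad D=A^2-1,\qquad \tau_n=T_n(A),\qquad u_n=S_n(A).$$
For odd $d>0$ we have $u_d=W_dW_d^*$, where the positive integers $W_d$ and $W^*_d$ satisfy
$$\tau_d-1=(A-1)W_d^2\quad\text{and}\quad\tau_d+1=(A+1)(W_d^*)^2.$$
An integer is called {\it rough} if it has no prime factor $\ls C$.

Section 2 contains lemmas on products of the numbers $\tau_n$, and Section 3 an auxiliary theorem on coprime values. In Section 4 we construct $t$. In Section 5 we bring in the two Pell equations, and in Section 6 we deduce the results stated above.

\section{Some lemmas on products of Lucas numbers}

We use the following classical facts (cf. \cite{Ca,Ri}).

\begin{enumerate}
\item[(L1)] $\tau_x\eq1\pmod6$. For odd $d$, the number $\tau_x$ is prime to $u_d$, and $\al^d\eq1\pmod{W_d}$. So $\tau_x$ modulo $W_d$ depends only on $\pm x$ modulo $d$.
\item[(L2)] Each prime factor $p$ of $u_{\la d}/u_\la$ satisfies $\gcd(p^3-p,d)>1$. Hence, if $d$ is rough and $C>\ell$, then $W_d$, $W_d^*$ and $\Psi_\ell(\tau_d)/\Psi_\ell(A)=W_{\ell d}/(W_\ell W_d)$ are rough integers.
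\item[(L3)] If $e$ and $n$ are prime to $2\ell$, and $\Psi$ is one of $X-1$, $T_\la$ and $\Psi_\ell$, then $\gcd(\Psi(\tau_e),\Psi(\tau_n))=\Psi(\tau_{\gcd(e,n)})$.
\item[(L4)] For each $o\gs1$ there is a prime $p\gs13o-1$ such that $\al$ has order $o$ in $\mathbb F_{p^2}^\times$.
\end{enumerate}
For (L4), apply Carmichael's theorem \cite{Ca}, that a real Lucas sequence has a primitive prime divisor at each index above 12, to the roots $2\pm\sqrt3$ and the index $Ko$.

Given nonzero integers $a_1,\ldots,a_s$, write
$$P(X_1,\ldots,X_s)=\prod_{a_i>0}\Big(\frac{X_i+X_i^{-1}}2\Big)^{a_i}-\prod_{a_i<0}\Big(\frac{X_i+X_i^{-1}}2\Big)^{-a_i}.$$

\begin{lemma}\label{Lem2.1}
Let $1\ls s\ls K-13$. Let $h,b_1,\ldots,b_s$ be positive integers without a common factor, the $b_i$ being distinct. Then there is an element $\beta$ of $\mathbb C$, or of $\overline{\mathbb F}_p$ for an odd prime $p$, with $\beta^h=\al$ and $P(\beta^{b_1},\ldots,\beta^{b_s})\ne0$.
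\end{lemma}

\begin{proof}
Write $2b_i/h=n_i/v_i$ in lowest terms, and put $U=\max n_i$ and $V=\max v_i$. Every odd prime factor of $h$ divides some $v_i$.

Suppose that $V<4U$. Among the $i$ with $n_i=U$ take the one with the largest $b_i$, and let $o=4b_i/\gcd(4b_i,h)\in\{U,2U\}$. The prime $p$ given by (L4) exceeds $V$ and $o$, so $p\nmid4b_ih$. Hence $\al=\beta^h$ for some $\beta\in\overline{\mathbb F}_p$ of order $4b_i$. Now $\beta^{b_j}+\beta^{-b_j}=0$ exactly when $b_j$ is an odd multiple of $b_i$. In that case $U\mid n_j$ and $b_j\gs b_i$, so $j=i$. Thus just one of the two products in $P$ vanishes.

Now let $V\gs4U$, and assume that $P$ vanishes for all $\beta=\al^{1/h}\exp(2\pi\sqrt{-1}\,y/h)$ with $y\in\Z$. Taking logarithms of absolute values, we see that
$$\sum_ja_j\sum_{m\gs1}\frac{(-1)^{m-1}}m\al^{-mn_j/v_j}\cos\frac{2\pi ymn_j}{v_j}$$
does not depend on $y$. Let $v_i=V$. The Fourier coefficient at the frequency $n_i/V$ vanishes, and it comes from the pairs $(j,m)$ with $v_j=V$ and $mn_j\eq\pm n_i\pmod V$. Such a pair has $mn_j=n_i$ or $mn_j\gs n_i+V/2$. Multiplying by $\al^{n_i/V}$, we get
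$$|a_i|\ls\sum_{v_j=V,\ n_j<n_i}|a_j|+4\al^{-1/2}S,\qquad\text{where }S=\sum_{v_j=V}|a_j|.$$
By induction on $n_i$ this yields $S\ls2^{s+2}\al^{-1/2}S<S$, a contradiction.
\end{proof}

By a {\it shape} we mean a finitely supported function $\vp:\Z^+\to\Q$. For a modulus $d$, consider the $\Q$-vector space spanned by the symbols $[x]$ with $x\in\Z/d\Z$, subject to $[-x]=[x]$ and $[0]=0$. Put $\vp*[x]=\sum_\la\vp(\la)[\la x]$, and extend this linearly.

\begin{lemma}\label{Lem2.2}
Let $a_1,\ldots,a_s\in\Q$, and let $E$ be a nonzero shape. If $C$ is large enough, then the following hold for every rough $d>1$ and all integers $x_i,y_i$.

{\rm (i)} If $s\ls K-13$, all $a_i\in\Z$, and $\prod\tau_{x_i}^{a_i}\eq1\pmod{W_d}$, then $\sum a_i[x_i]=0$.

{\rm (ii)} If $E*\sum a_i[x_i]=0$, then $\sum a_i[x_i]=0$.

{\rm (iii)} Suppose that the $a_i$ are distinct and nonzero, and that so are the $[x_i]$. If $\sum a_i[x_i]=\sum a_i[y_i]$, then $x_i\eq\pm y_i\pmod d$ for all $i$.
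\end{lemma}

\begin{proof}
(i) Take a sequence of counterexamples in which the least prime factor of $d$ tends to infinity. After collecting equal symbols and passing to a subsequence, we may assume that $s\gs1$, that the $a_i$ are fixed and nonzero, and that the $[x_i]$ are distinct and nonzero. By a diagonal argument, we may also assume that each relation $k_0+\sum k_ix_i\eq0\pmod d$ with $k_i\in\Z$ is eventually true or eventually false. Let $G$ be the abelian group with generators $g_0,\ldots,g_s$ (standing for $1,x_1,\ldots,x_s$) and with the eventually true relations. It is torsion-free and $g_0\ne0$. So we may write $G=\Z\oplus\Z^v$, with $g_0=(h,0)$, $h\gs1$ and $g_i=(b_i,\mathbf y_i)$.

Expand $P(\al^{x_1},\ldots,\al^{x_s})\eq0\pmod{W_d}$, clear the powers of $2$, and collect the monomials according to their classes in $G/\Z g_0$. We get $\sum_\kappa c_\kappa\al^{e_\kappa}\eq0\pmod{W_d}$, where the $c_\kappa\in\Z[\sqrt3]$ are fixed and the mutual distances of the $e_\kappa$ on the circle $\mathbb R/d\Z$ tend to infinity. After multiplying by a power of $\al$, we may take $|e_\kappa|\ls d/2-g$ with $g\to\infty$. Both conjugates of the sum are then $o(\al^{d/2})=o(W_d)$, so the sum is zero. If some $c_\kappa$ were nonzero, the one with the largest $e_\kappa$ would dominate. So all $c_\kappa$ vanish. This means that
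\begin{equation}\label{2.1}
P(\beta^{b_1}\mathbf Z^{\mathbf y_1},\ldots,\beta^{b_s}\mathbf Z^{\mathbf y_s})=0
\end{equation}
identically in $\mathbf Z$, whenever $\beta^h=\al$ in a field of characteristic $\ne2$.

If all $\mathbf y_i$ vanish, this contradicts Lemma \ref{Lem2.1}, applied to the $|b_i|$. Otherwise take $\beta>1$ real, and substitute powers of one variable $z$ for $\mathbf Z$, so that the distinct vectors among $0,\pm\mathbf y_i$ go to distinct integers $0,\pm y_i$. Choose $i$ with $|y_i|$ maximal. At $z=\beta^{-b_i/y_i}\exp(\pi\sqrt{-1}/(2y_i))$ the $i$th factor in (\ref{2.1}) vanishes and no other one does. This is again a contradiction.

(ii) Let $\la_0$ be the largest element of the support of $E$. If $[x]\ne0$ occurs in $\sum a_i[x_i]$, then $\la_0x\eq\pm\la x'\pmod d$ for some $\la<\la_0$ and some $[x']$ that also occurs. Iterating, we reach a cycle. Then $(\la_0^m\pm\la_1\cdots\la_m)x\eq0\pmod d$ for some $[x]\ne0$, with $1\ls m\ls s$ and all $\la_j<\la_0$. This is impossible if $C>2\la_0^s$.

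(iii) Exactly $s$ symbols occur on the left. So the $[y_i]$ are a permutation of the $[x_i]$ which preserves the coefficients.
\end{proof}

\begin{remark}
Part (i) is an analogue modulo $W_d$ of Franz's lemma \cite{Fr} on the independence of cyclotomic numbers.
\end{remark}

For a shape $\vp$ and $i\in\{1,2\}$, put
$$F_\vp(X)=\prod_\la\Big(\frac{X^\la+X^{-\la}}2\Big)^{\vp(\la)},\qquad \vp^{(i)}(X)=\Big(X\frac{d}{dX}\Big)^i\log F_\vp(X)\in\Q(X).$$
We evaluate $F_\vp$ only when $\vp$ is integer-valued, and then $F_\vp(\al^x)=\prod\tau_{\la x}^{\vp(\la)}$. Note that $\vp^{(i)}(1/X)=(-1)^i\vp^{(i)}(X)$. Given an odd $L\in\Z^+$, we call $\vp$ {\it flat at} $c\in\Z$ if $\vp^{(1)}$ and $\vp^{(2)}$ vanish at $\al^c\theta$ for all $\theta$ with $\theta^L=1$. Flatness at $c$ and flatness at $-c$ are equivalent.

\begin{lemma}\label{Lem2.4}
Let $\mathcal C\subset\Z^+$ be finite.

{\rm (i)} Some nonzero shape is flat on $\mathcal C\cup\{0\}$.

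{\rm (ii)} For $\mathcal C_1\subseteq\mathcal C$, every shape is a sum $\vp_1+\vp_2$ with $\vp_1$ flat on $\mathcal C_1$ and $\vp_2$ flat on $\mathcal C\setminus\mathcal C_1$.

{\rm (iii)} Let $c\in\mathcal C$, and let $b(o,i)\in\Q$ for $o\mid L$ and $i\in\{1,2\}$. Some shape $\vp$ is flat on $\mathcal C\setminus\{c\}$ and satisfies $\vp^{(i)}(\al^c\theta)=b(o,i)D^{i/2}$ whenever $\theta$ has order $o$.

The shapes in {\rm (i)} and {\rm (iii)}, and $\vp_1$ in {\rm (ii)}, can be chosen with support of size at most $4L^2(|\mathcal C|+1)+1$.
\end{lemma}

\begin{proof}
Each part asks for a solution of at most $4L^2(|\mathcal C|+1)$ linear equations over $\Q$. This proves (i) and the last assertion.

We claim that the functionals $\vp\mapsto\vp^{(i)}(\al^c\theta)$, with $c\in\mathcal C$, $\theta^L=1$ and $i\in\{1,2\}$, are linearly independent over $\mathbb C$. For $|X|>1$ we have
$$\log(X^\la+X^{-\la})=\la\log X+X^{-2\la}-\tfrac12X^{-4\la}+\cdots.$$
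Apply a linear relation with coefficients $\gamma_{c,\theta,i}$ to the indicator function of $\la$, and let $\la\to\infty$. The contributions of $\la\log X$ must cancel. For the least $c$ present in the relation we then get $\sum_\theta(4\la^2\gamma_{c,\theta,2}-2\la\gamma_{c,\theta,1})\theta^{-2\la}\to0$. As the $\theta^2$ are distinct, these coefficients vanish. This proves the claim.

So the equations for $\vp_1$ in (ii), and for $\vp$ in (iii), have a solution with values in the field generated by $\al$ and the $\theta$. An automorphism of this field sends $(\al,\sqrt D)$ to $(\al^{\pm1},\pm\sqrt D)$, and so it permutes the equations up to sign. The average of the conjugate solutions is a rational solution.
\end{proof}

We end this section with some $p$-adic notation. For a prime $p\nmid6D$ we work in an unramified extension of $\Q_p$ containing $\al$, and write
\begin{equation}\label{2.2}
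\al=\omega\exp\eta,\qquad h=\ord_p\eta\gs1,
\end{equation}
with $\omega$ a root of unity. The symbol $O(y)$ denotes an integral multiple of $y$. If $\omega^n=\pm1$, then $\ord_p(\al^n\mp1)=h+\ord_pn$, and $\ord_p(\tau_n\mp1)$ is twice this number. If $\vp$ is integer-valued, $p\mid y$, and $X$ is a unit whose order modulo $p$ is not divisible by $4$, then
\begin{equation}\label{2.3}
F_\vp(X\exp y)=F_\vp(X)\exp\big(\vp^{(1)}(X)y+\tfrac12\vp^{(2)}(X)y^2+O(y^3)\big).
\end{equation}

\section{An auxiliary theorem}

From now on the r.e. set $\mathcal A$ is fixed.

\begin{lemma}\label{Lem3.1}
There are forms $f_k=\sum_{j=1}^\nu b_{kj}x_j^{\da_k}$ $(1\ls k\ls\mu)$, with $3\mid\nu$, $\nu\gs9$, $b_{kj}\in\Z$ and $\da_k\in\{1,2\}$, having the following properties. In each common zero, every triple $(x_{3i-2},x_{3i-1},x_{3i})$ is an arithmetic progression. Whether a list of such progressions is a common zero depends only on the vector $(\xi_i)$ of their differences, up to a nonzero factor. Finally, $a\in\mathcal A$ if and only if a common zero has all $\xi_i\in\Z$, $\xi_1=1$ and $\xi_2=a$.
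\end{lemma}

\begin{proof}
By Matiyasevich's theorem, $\mathcal A$ is described by the conditions $\xi_1=1$ and $\xi_2=a$, some homogeneous linear equations, and some equations $\xi_i\xi_j=\xi_k\xi_1$, in integer unknowns. With new unknowns for $\xi_i+\xi_j$ and $\xi_k+\xi_1$, the last equations become diagonal quadratic ones. Replace $\xi_i$ by $x_{3i}-x_{3i-1}$ in the linear equations, and $\xi_i^2$ by $x_{3i-2}^2-2x_{3i-1}^2+x_{3i}^2$ in the quadratic ones. Then add the forms $x_{3i-2}-2x_{3i-1}+x_{3i}$.
\end{proof}

Choose distinct odd primes $\ell_1,\ldots,\ell_\mu$, and put
\begin{gather*}
L=\ell_1\cdots\ell_\mu,\qquad N=50!\,L,\qquad c_j=100^jN\quad(1\ls j\ls\nu),\\
A_1=\tau_{2N}+\tau_2,\qquad A_2=\tau_{2N}-1,\qquad A_3=\tau_2+1=A_1-A_2,\\
\mathcal K=\{0,1,3,7\},\quad\mathcal L=\{0,1,4,5\},\quad\mathcal S_0=\{16l/k:\ |l|\ls10,\ 1\ls k\ls14\}.
\end{gather*}
The {\it weight} of an element $x$ of a four-element set is $a_x=\prod_{x'\ne x}(x-x')^{-1}$. Thus
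\begin{equation}\label{3.1}
\sum a_x=\sum a_xx=\sum a_xx^2=0.
\end{equation}
The weights on $\mathcal K$ and $\mathcal L$ are proportional to $(-8,14,-7,1)$ and $(-3,5,-5,3)$, so their sixteen products are distinct. Neither set contains a three-term arithmetic progression. Choose an integer $s_1$, and then an integer $s_2$, so large that for each nonzero $s\in\mathcal S_0$ the set $\{0,s,s_1,s_2\}$ has distinct weights and contains no such progression. Let $\mathcal S=\mathcal S_0\cup\{s_1,s_2\}$. Its nonzero elements exceed $1$ in absolute value.

The {\it registers} are the following linear polynomials in $r,H,z_7,\ldots,z_\nu$:
\begin{gather*}
H,\qquad H'=\frac{A_1H-A_3}{A_2},\qquad y_s=\frac{r+sH}{1+s}\quad(s\in\mathcal S),\\
y_{\ve,s}=\frac{\ve+N(r+sH)}{\ve+N(1+s)}\quad(\ve=\pm1,\ s\in16\mathcal K),\\
z_{jkl}=z_j+N(kr+16lH)\quad(7\ls j\ls\nu,\ k\in\mathcal K,\ l\in\mathcal L).
\end{gather*}
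In particular $r=y_0$ and $z_j=z_{j00}$ are registers. The intended value of $H$ is
\begin{equation}\label{3.2}
H(r)=\frac{\tau_{Nr+1}\tau_{Nr-1}}{\tau_{N+1}\tau_{N-1}}=\frac{\tau_{2Nr}+\tau_2}{A_1},\qquad\text{which gives}\quad H'=\frac{\tau_{2Nr}-1}{A_2}.
\end{equation}
As $\al^p\eq\al^{\pm1}\pmod p$, we have $H(p)\eq1\pmod p$ for large primes $p$.

A quantity is called {\it fixed} if it depends neither on $a$ nor on $C$. The constant $C$ is chosen after all fixed quantities, and is sufficiently large in terms of them. In particular, the finitely many nonzero fixed rational numbers that we meet are units modulo every rough number. Given $a\in\N$, we use (L4) to compute primes $\Lambda$ and $\Pi$ such that
\begin{equation}\label{3.3}
\Pi>\Lambda+1,\qquad\Lambda>\max\{a,C\},\qquad\al\text{ has order }\Lambda\text{ modulo }\Pi.
\end{equation}
For $j\ls6$ we define integers $Z_j$ by
$$(Z_1-c_1,\ldots,Z_6-c_6)=(1-6\Pi,\,1,\,1+6\Pi,\,1-6\Pi a,\,1,\,1+6\Pi a).$$
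The {\it base point} is $r=3$, $H=H(3)$, $z_j=1+c_j$. Since $H(3)>\al^{3N}$, every register exceeds $1$ in absolute value there.

\begin{theorem}\label{Th3.2}
Let $a\in\mathcal A$. There are integers $z_7,\ldots,z_\nu$ and infinitely many primes $r$ such that, with $H=H(r)$, the following hold.

{\rm (i)} $(Z_1-c_1,\ldots,Z_6-c_6,z_7-c_7,\ldots,z_\nu-c_\nu)$ is a common zero of the $f_k$.

{\rm (ii)} $(r,H,z_7,\ldots,z_\nu)$ is congruent to the base point modulo $\Pi$, and $z_j\mid r-1$.

{\rm (iii)} The registers are pairwise coprime rough positive integers, prime to $\Pi$.
\end{theorem}

\begin{proof}
Let $r^*$ be the profinite unit with component $3$ at $\Lambda$ and $\Pi$, and component $1$ at all other primes. Then $H(r^*)$ is a well-defined profinite integer. Its component is $1$ at each prime $p\ls C$, and $H(r^*)\eq1\pmod\Lambda$.
\smallskip

{\it Step 1. We choose the $z_j$ so that at $r=r^*$ no prime divides two registers, and no prime factor of $C!\Lambda\Pi$ divides any register.}

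Take integers $\xi_i$ as in Lemma \ref{Lem3.1}. For $i\gs3$, let the $i$th triple of the numbers $z_j-c_j$ be
$$(w+b_i-6\Pi\xi_i,\ w+b_i,\ w+b_i+6\Pi\xi_i),$$
where $b_i\eq1\pmod\Pi$ and $w$ is a multiple of $C!\Lambda\Pi$. Then (i) holds. We can choose the $b_i$ so that no $z_{jkl}$ is divisible by a prime $p\mid C!\Lambda$. Indeed, $b_i$ must avoid one class modulo $p$ if $p\ls3$, at most three classes if $p<50$, and at most 48 classes otherwise. The other registers are units at these primes, and all registers are units at $\Pi$.

Now let $p\nmid C!\Lambda\Pi$, so that $r^*\eq1\pmod p$. Put $r=1$ and regard the registers as polynomials in $H$. Those not involving $w$ are either equal to $1$, or have the distinct fixed roots $0$, $A_3/A_1$, $-1/s$ and $-(N+\ve)/(Ns)$. So $p$ divides at most one of them. Let $\mathcal F$ consist of these polynomials and of the differences of two distinct $z_{jkl}$. Its members do not depend on $w$, and they do not vanish at $H=1$, as one sees modulo $\Pi$. Call $p$ {\it exceptional} if $H(r^*)$ is a root modulo $p$ of a member of $\mathcal F$. If $p$ divides two registers, then $p$ is exceptional and divides some $z_{jkl}$. If moreover $p$ is large, then $H(r^*)$ is congruent to one of finitely many rational numbers, so $p$ divides one of finitely many linear polynomials in $w$ with nonzero leading coefficient.

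We count the exceptional primes $p\ls x$. Let $m$ be the largest divisor of the order of $\al$ modulo $p$ that is composed of $\Lambda$ and $\Pi$. Then $\al^{r^*}\eq\al\zeta$ with $\zeta$ of order $m$. For $m=1$ there are only finitely many exceptional primes. For $m>1$ and a complex $\zeta$ of order $m$, the number $(\al\zeta)^{2N}+(\al\zeta)^{-2N}$ is not real and has bounded conjugates. Taking norms, we find $O(m)$ exceptional primes. There are also only $O(x/m)$ of them, since $p\eq\pm1\pmod m$. Summing over $m$, we get $O(\sqrt x\log^2x)$ in all.

Take $Z$ large, and restrict $w$ to a residue class for which no exceptional $p\ls Z$ divides any $z_{jkl}$. This is possible as $p>C>16\nu$. The exceptional primes above $Z$ exclude a subset of this class of upper relative density $O(\sum1/p)<1$, where the sum is over those primes. So there are arbitrarily large admissible $w$. We take one so large that all $z_j$ are positive and no two nonconstant registers are proportional as polynomials in $r$ and $H$.
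\smallskip

{\it Step 2. We choose $r$.} Let $Z_0$ be large, and let $r$ run through the primes congruent to $r^*$ modulo a sufficiently high power of $Z_0!$. For large $r$, condition (ii) holds, the registers are rough positive integers prime to $\Pi$, and no prime $p\ls Z_0$ divides two of them. If a prime $p>Z_0$ divides two registers, then the corresponding lines in the $(r,H)$-plane meet in a rational point $(r_0,H_0)$, and
\begin{equation}\label{3.4}
r\eq r_0\pmod p,\qquad H(r)\eq H_0\pmod p.
\end{equation}
By the theorems of Dirichlet and Mertens, those $r$ with $r\not\eq r_0\pmod p$ for all such points and all $p\in(Z_0,Z]$ have relative density $\gg(\log Z)^{-O(1)}$. So it suffices to show, for each point, that the primes $r$ satisfying (\ref{3.4}) for some $p>Z$ have upper relative density $O(Z^{-1/4})$.

Let $o_p$ be the order of $\al$ modulo $p$. There are $O(y^2)$ primes with $o_p\ls y$. Splitting each dyadic range at $o_p=p^{1/3}$, we obtain $\sum_{p>Z}1/\phi(po_p)\ll Z^{-1/4}$, where $\phi$ is Euler's function. For each $p$, (\ref{3.4}) confines $r$ to at most $4N$ classes modulo $po_p$. Now count the primes $r\ls x$. The primes $p\ls\log^6x$ contribute $O(Z^{-1/4}x/\log x)$, by the Brun--Titchmarsh inequality \cite{HR}. The primes with $\log^6x<p\ls x^{3/4}$ contribute $\ll\sum(x/(po_p)+1)=o(x/\log x)$.

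Let $p>x^{3/4}$ and $r_0=c/b$ with $b>0$. If $c=0$, then $p=r$, and so $H_0=1$ once $x$ is large. But $y_0$ is the only register vanishing at $(0,1)$. Hence $c\ne0$. For $r\ne r_0$ write $br-c=mp$, so that $0<|m|\ll x^{1/4}$. Then $\al^{br}\eq\al^{c\pm m}$, and (\ref{3.4}) gives
$$T_b(A_1H_0-\tau_2)\eq\tau_{2N(c\pm m)}\pmod p.$$
When the two sides are different rational numbers, there are $O(|m|)$ such $p$. These cases contribute $O(x^{1/2})$. The two sides are equal for boundedly many $m$, and then $r$ and $(br-c)/m$ are both prime. By Brun's sieve \cite{HR}, this happens for $O(x/\log^2x)$ values of $r$. The proof is complete.
\end{proof}

\begin{remark}
The division into ranges of $p$ in Step 2 is familiar from work on integers $n$ dividing the $n$th term of a linear recurrence; cf. \cite{ALPS}.
\end{remark}

\section{Coding by a single rational number}

A {\it term} is a nonzero integer multiple of a register. A {\it frame} is one of the following families of terms, with the weights defined in Section 3 (multiplied together in the last case):
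\begin{enumerate}
\item[(F1)] $\{N(r+sH):\ s\in\Sigma\}$, where $\Sigma=16\mathcal K$, or $\Sigma=\{0,s',s_1,s_2\}$ with $0\ne s'\in\mathcal S_0$;
\item[(F2)] $\{x_{\ve,s}:\ s\in16\mathcal K\}$ for $\ve=\pm1$, where $x_{\ve,s}=\ve+N(r+sH)$;
\item[(F3)] $\{z_{jkl}:\ k\in\mathcal K,\ l\in\mathcal L\}$ for $7\ls j\ls\nu$.
\end{enumerate}
The weights in each frame are distinct and nonzero. If $x,x',x''$ are distinct members of a frame, then $x'-x$ and $x'+x''-2x$ are terms whose registers do not belong to that frame. For (F1) and (F2) they are multiples of $H$. For (F3) they are multiples of $H$ or of some $y_s$, since $kr+16lH=(k+16l)y_{16l/k}$ when $k\ne0$.

A {\it block} is one of the following formal sums of terms:
\begin{enumerate}
\item[(B1)] $\sum_xa_x[x]$, for each frame;
\item[(B2)] $\sum_xa_x[x]-\sum_{x\ne x_0}a_x[x-x_0]$, for each frame and each of its members $x_0$;
\item[(B3)] $[A_1H]$, and also $[A_2H']$.
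\end{enumerate}
The block (B1) of the frame $\{N(r+sH):s\in16\mathcal K\}$ is called {\it special}.

We form a finite list of {\it summands} $g$. Each occurrence $a_g[x_g]$ of a term in a block is a summand. There are also eight {\it extra} summands, whose terms $x_g$ are the $x_{\ve,s}$, and six {\it empty} summands $g_1,\ldots,g_6$, with $x_g=0$. For $j\gs7$, let $g_j$ be the occurrence of $z_j$ in its block (B1). Put $c_g=c_j$ if $g=g_j$, and $c_g=N$ for all other $g$. To each summand we attach two new variables $m_g$ and $m'_g$, its {\it masks}. Their task is to cancel the summand wherever it is not wanted.

Let $d$ be a register or $\Pi$. Certain summands are {\it exposed} at $d$, and each of them receives an integer {\it nominal value} $x_g^{(d)}$, by the following rules.
\begin{enumerate}
\item[(E1)] At $r$ and at $H$ all summands are exposed. The nominal values are obtained by putting $r=z_j=0$, with $H=1$ for $d=r$ and $H=0$ for $d=H$.
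\item[(E2)] At $\Pi$ the blocks (B1) and (B3) are exposed. The nominal values are congruent modulo $\Pi$ to the values at the base point.
\item[(E3)] At a register $d\ne r,H$, all multiples of $d$, and all blocks (B2) in which $x_0$ is a multiple of $d$, are exposed with nominal values $0$.
\item[(E4)] The summand $Nr$ of the special block is exposed at $z_j$ with nominal value $N$, and at $y_{\ve,0}$ with nominal value $-\ve$. The block $[A_1H]$ is exposed at $H'$ with nominal value $A_3$.
\item[(E5)] The empty summands are exposed everywhere, with nominal value $0$.
\end{enumerate}
Put $c_g^{(d)}=c_g$, except that $c_{g_j}^{(H')}=Z_j$ for $j\ls6$.

Next we assign shapes, using Lemma \ref{Lem2.4}. Let $\mathcal C$ consist of $0$, $N$, $2N$, the $c_j$, and the absolute values of the nominal values in (E1). Let $E\ne0$ be a shape flat on $\mathcal C$.

A summand $a_g[x_g]$ of a block $\beta$ receives the shape $\vp_g=\gamma_\beta a_gE$, with integers $\gamma_\beta>0$ to be specified. An empty summand receives $\vp_g=0$. Write the shape supported at $\la=1$ with value $\tau_{N+1}\tau_{N-1}/(Nu_2)$ as $\vp_1+\vp_2$, with $\vp_1$ flat at $1$ and $16N\pm1$, and $\vp_2$ flat at $48N\pm1$ and $112N\pm1$. The extra summands $x_{\ve,0},x_{\ve,16},x_{\ve,48},x_{\ve,112}$ receive the shapes
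$$-\ve\vp_1/16,\qquad\ve\vp_1/16,\qquad-\ve\vp_2/64,\qquad\ve\vp_2/64.$$
For $1\ls j\ls\nu$, let $J_j$ be a shape flat at $2N$ such that, for $\theta^L=1$,
\begin{equation}\label{4.1}
J_j^{(i)}(\al^{c_j}\theta)=\begin{cases}i!\,b_{kj}D^{i/2}&\text{if $\theta$ has order $\ell_k$ and }i=\da_k,\\0&\text{otherwise.}\end{cases}
\end{equation}
Put $J_g=J_j$ if $g=g_j$, and $J_g=0$ otherwise. Write $-\vp_g=\vp_{g,1}+\vp_{g,2}$ with $\vp_{g,1}$ flat at $c_g$ and $\vp_{g,2}$ flat at $2N$. The masks $m_g$ and $m_g'$ receive the shapes
$$\psi_g=\vp_{g,1}+J_g+\Gamma_gE\quad\text{and}\quad\chi_g=\vp_{g,2}-J_g-\Gamma_gE,$$
with integers $\Gamma_g>0$. Thus $\vp_g+\psi_g+\chi_g=0$.

Given a finite set of rational numbers, any sufficiently fast increasing integers $\gamma_\beta$ have the property that a relation $q_0+\sum\gamma_\beta q_\beta=0$, with all $q$'s in that set, forces every $q_\beta$ to vanish. We choose first the $\gamma_\beta$ and then the $\Gamma_g$ in this way, for the finite sets of coefficients that can occur in the proof of Theorem \ref{Th4.3}. Finally we multiply all $\vp_g,\psi_g,\chi_g$ by one positive integer $\sigma$, so that their values become even integers.

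Suppose that positive integers are assigned to the registers and the masks, with no relation among them assumed. Each term, being a multiple of one register, then has a value. Define
\begin{align}
t&=\prod_gF_{\vp_g}(\al^{x_g})F_{\psi_g}(\al^{m_g})F_{\chi_g}(\al^{m_g'}),\label{4.2}\\
\rho_d&=\prod_{g\text{ exposed at }d}F_{\vp_g}\big(\al^{x_g^{(d)}}\big)F_{\psi_g}\big(\al^{c_g^{(d)}}\big)F_{\chi_g}(\al^{2N}).\notag
\end{align}
The positive rational numbers $\rho_d$ do not depend on the assignment, and only $\rho_\Pi$ and $\rho_{H'}$ depend on $a$. The assignment is called {\it consistent} if the integers are pairwise coprime, rough and prime to $\Pi$, and
\begin{equation}\label{4.3}
t\eq\rho_d\pmod{W_d}\quad\text{for every register $d$ and for }d=\Pi.
\end{equation}

The number of summands and the size of $\mathcal C$ are bounded independently of $K$. By the last assertion of Lemma \ref{Lem2.4}, so is the number of powers $\tau_x^{b}$ making up $t/\rho_d$. We choose $K$, before the shapes, to exceed this bound by $13$.

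\begin{lemma}\label{Lem4.1}
Give the registers the values in Theorem \ref{Th3.2}, with $r$ large. This extends to a consistent assignment in which $m_g\eq c_g^{(d)}$ and $m'_g\eq2N\pmod d$ whenever $g$ is exposed at $d$.
\end{lemma}

\begin{proof}
Impose these congruences, together with $m_g\eq m_g'\eq x_g\pmod d$ whenever $g$ is not exposed at $d$. All the prescribed residues are units. For the $Z_j$ modulo $H'=(u_{Nr}/u_N)^2$ this follows from (L2), since $r$ is a large prime. By Dirichlet's theorem we can take the masks to be distinct large primes.

Modulo $W_d$, each unexposed summand is cancelled by its masks, and the masks of an exposed summand give the corresponding factors of $\rho_d$. It remains to see that, within each block, $\sum a_g[x_g]=\sum a_g[x_g^{(d)}]$ over the exposed summands, and likewise for the extra summands. Under (E2)--(E4) this is clear from the definitions and Theorem \ref{Th3.2}(ii). Modulo $r$, every term outside the frames (F3) is congruent to its nominal value, because $H\eq1\pmod r$. The sum over a frame (F3) vanishes on both sides, by (\ref{3.1}). Modulo $H$, the blocks (B1) and (B2) vanish on both sides by (\ref{3.1}), the extra summands cancel in pairs, and the blocks (B3) have their nominal values.
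\end{proof}

For the converse we need an elementary lemma.

\begin{lemma}\label{Lem4.2}
Let $d_0,\ldots,d_n>3C_0$ be pairwise coprime odd integers, and let $X_i$ be a multiple of $d_i$ with $|X_i|\ls C_0d_i$. Let $\Delta_0,\ldots,\Delta_n$ be integers whose mutual differences are prime to all the $d_i$ and at most $C_0\max d_i$ in absolute value. If $X_j\eq\pm(\Delta_j-\Delta_i)\pmod{d_i}$ for all $i\ne j$, then there is an integer $Z$ with $X_i=\pm(Z+\Delta_i)$ for all $i$.
\end{lemma}

\begin{proof}
We may assume that $d_0$ is the largest $d_i$ and that $\Delta_0=0$. For $j>0$ and suitable signs, $\pm X_j\pm X_0-\Delta_j$ is divisible by $d_0d_j$ and at most $3C_0d_0$ in absolute value. So it is zero, and $X_j=\pm(X_0+\ve_j\Delta_j)$ with $\ve_j=\pm1$. If $\ve_i\ne\ve_j$, then $X_j\eq\pm(\Delta_i+\Delta_j)\pmod{d_i}$. Hence $d_i$ divides $2\Delta_i$ or $2\Delta_j$, which is excluded. So all $\ve_j$ are equal, and we take $Z=\ve_1X_0$.
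\end{proof}

\begin{theorem}\label{Th4.3}
In a consistent assignment all registers exceed $C$. Let $H$ and $H'$ denote the values of these two registers. There are integers $r,Z_+,Z_-,Z_7,\ldots,Z_\nu$ with the following properties.

{\rm (i)} Up to sign, the members of the frames {\rm (F1), (F2), (F3)} have the values $N(r+sH)$, $Z_\pm+NsH$ (for $\ve=\pm1$) and $Z_j+N(kr+16lH)$ respectively.

{\rm (ii)} $H\eq\pm1$ and $H'\eq\pm1\pmod r$. Also $|r|\gs\Pi-3$, $H\gs8N|r|$, and $Z_j\eq\pm(1+c_j)\pmod\Pi$.

{\rm (iii)} $\{|Z_+|,|Z_-|\}=\{N|r|-1,N|r|+1\}$, $A_2H'=A_1H\pm A_3$, and $|Z_j|\ls|r|+1$ for $j\gs7$.

{\rm (iv)} $m_g\eq\pm c_g$ and $m_g'\eq\pm2N$ modulo $r$, and also modulo $H$, for all $g$.

{\rm (v)} If $H=H(r)$, then $A_2H'=\tau_{2Nr}-1$ and $m_{g_j}\eq\pm Z_j\pmod{H'}$ for $1\ls j\ls\nu$.
\end{theorem}

\begin{proof}
Let $d>1$ be a register or $\Pi$. By (\ref{4.3}) and Lemma \ref{Lem2.2}(i),
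$$\sum_g\big(\vp_g*[x_g]+\psi_g*[m_g]+\chi_g*[m_g']\big)=\sum_{g\text{ exposed}}\big(\vp_g*[x^{(d)}_g]+\psi_g*[c_g^{(d)}]+\chi_g*[2N]\big).$$
Compare the coefficients of each symbol. By the choice of the $\Gamma_g$ and Lemma \ref{Lem2.2}(ii), the element $[m_g]-[m_g']$ equals $[c_g^{(d)}]-[2N]$ if $g$ is exposed, and $0$ otherwise. For the moment we set aside $d=H'$. For the other $d$, the symbols $[c_g^{(d)}]$ and $[2N]$ are distinct and nonzero, so
\begin{equation}\label{4.4}
m_g\eq\pm c_g^{(d)}\ \text{ and }\ m_g'\eq\pm2N\pmod d\quad\text{if $g$ is exposed at }d.
\end{equation}
For $d=H'$ the same holds for the nonempty summands. For an empty summand we have $\chi_g=-\psi_g$, so its contributions to the two sides cancel in any case. Now remove the exposed masks from both sides, and use $\psi_g+\chi_g=-\vp_g$ for the others. By the choice of the $\gamma_\beta$ and Lemma \ref{Lem2.2}(ii), each block satisfies
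\begin{equation}\label{4.5}
\sum_ga_g[x_g]=\sum_{g\text{ exposed}}a_g[x_g^{(d)}]+\sum_{g\text{ not exposed}}a_g[m_g].
\end{equation}
We apply Lemma \ref{Lem2.2}(iii) to these identities repeatedly.

{\it The modulus $\Pi$.} At the base point the members of each frame are nonzero and distinct up to sign, since $H(3)>\al^{3N}$. The blocks (B1) and (B3) show that each register is congruent modulo $\Pi$, up to sign, to its value at the base point. So no register equals $1$, and all of them exceed $C$. Moreover $y_0\eq\pm3\pmod\Pi$, whence $y_0\gs\Pi-3$.

{\it The modulus $y_0$.} The blocks (B3) give $H\eq\pm1$ and $H'\eq\pm1\pmod{y_0}$. Write $H=ky_0\pm1$. If $k\ls8N$, then the congruence $\pm H(3)\eq\pm3k\pm1\pmod\Pi$ would be an equality, which is absurd. So $H\gs8Ny_0$.

{\it The frames.} Modulo $H$, the block (B1) of a frame vanishes by (\ref{4.5}). Hence two of its members are congruent up to sign. They are not equal up to sign, so the largest register of the frame is at least a fixed positive multiple of $H$.

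Consider a frame (F1) or (F2), a member $x_0$, and the register $d$ of $x_0$. Modulo $d$, the block (B2) gives
$$\sum_{x\ne x_0}a_x[x]=\sum_{x\ne x_0}a_x[x-x_0].$$
(For $d=y_0$ as well, the nominal values of this block cancel.) The symbols on the right are distinct and nonzero, because the numbers $x-x_0$, and their sums and differences, are nonzero fixed multiples of $H$. So the value of $x$ is congruent modulo $d$, up to sign, to the value of the term $x-x_0$. Thus Lemma \ref{Lem4.2} applies, and the members of the frame have the values $\pm(Z+NsH)$ for one integer $Z$. For (F2) this defines $Z_\pm$. For (F1) we have $Z=\pm Ny_0$. Two frames (F1) sharing a member with $s\ne0$ have the same $Z$, and all frames (F1) are linked in this way. So $Z=Nr$ for one $r=\pm y_0$.

It follows that every term $N(kr+16lH)$ with $|k|\ls14$ and $|l|\ls10$ has, up to sign, the value computed from these $r$ and $H$. These values are prime to the $z_{jkl}$, and are at most a fixed multiple of $H$. Hence the same argument applies to the frames (F3). This proves (i) and (ii), while (iv) follows from (\ref{4.4}).

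{\it Proof of} (iii). The members of the special block are nonzero and distinct up to sign modulo $z_j$ and modulo $y_{\ve,0}$, since their sums and differences are nonzero fixed multiples of $H$ or of some $y_s$. By (E4) and (\ref{4.5}), we get $r\eq\pm1\pmod{z_j}$ and $Nr\eq\pm1\pmod{y_{\ve,0}}$. The first congruence gives $|Z_j|\ls|r|+1$. The blocks (B1) of the frames (F2), taken modulo $r$, give $Z_\pm\eq\pm1\pmod r$ with independent signs. Lemma \ref{Lem4.2} with $n=1$ shows that $|Z_+|$ and $|Z_-|$ lie in $\{N|r|\pm1\}$. They are different, being fixed multiples of different registers. In the same way, $A_1H\eq\pm A_3\pmod{H'}$ and $A_2H'\eq\pm A_3\pmod H$ yield $A_2H'=A_1H\pm A_3$.

{\it Proof of} (v). Let $H=H(r)$. Then $A_2\mid A_1H-A_3$ and $0<2A_3<A_2$, so $A_2H'=A_1H-A_3=\tau_{2Nr}-1$. As $a<\Pi\ls|r|+3$, all $Z_j$ are $O(r^2)$, while $H'$ is exponentially large in $|r|$. For $j\ls6$ we have $Z_j\eq1+c_j\pmod\Pi$, so $Z_j\ne0,\pm2N$. Hence (\ref{4.4}) also holds for $d=H'$ and $g=g_j$.

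Let $j\gs7$. We claim that the members of the $j$th frame (F3) are distinct up to sign modulo $H'$. Their differences are prime to $H'$. The sum of two members, multiplied by $A_1$, is congruent to
$$A_1\big(2Z_j+N(k+k')r\big)+16N(l+l')A_3.$$
This number is smaller than $H'$ in absolute value, and it is nonzero because $C<|Z_j|\ls|r|+1$. This proves the claim. No summand of the corresponding block (B1) is exposed at $H'$, so (\ref{4.5}) gives $m_{g_j}\eq\pm Z_j\pmod{H'}$.
\end{proof}

For the assignment in Lemma \ref{Lem4.1}, these conclusions hold with the given $r$, with $Z_\pm=Nr\pm1$, and with $Z_j=z_j$ for $j\gs7$. We shall always make this choice in that case.

Form products as in (\ref{4.2}), omitting the factors $F_{\vp_g}(\al^{x_g})$ for which $x_g$ belongs to a frame (F3), and replacing each remaining argument by any number $\al^{\pm c}\theta$ with $c\in\mathcal C$ and $\theta^L=1$. This gives a fixed finite set of nonzero algebraic numbers. Let $f\in\Z[X]$ be a fixed polynomial without multiple roots that vanishes on this set.

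\begin{theorem}\label{Th4.4}
Take a consistent assignment and keep the notation of Theorem \ref{Th4.3} and {\rm (\ref{2.2})}.

{\rm (i)} Let $p\mid W_H^*$ and $w=\ord_pW_H^*=h+\ord_pH$. Then
\begin{equation}\label{4.6}
\frac t{\rho_H}=1+\sigma\Phi\sqrt D\,\eta+O(p^{2w}),\qquad\text{where}\quad\Phi=\frac{\tau_{N+1}\tau_{N-1}}{u_2}\,H\Big(\frac{u_{Z_+}}{\tau_{Z_+}}-\frac{u_{Z_-}}{\tau_{Z_-}}\Big).
\end{equation}
If $\Phi\eq1\pmod{W_H^*}$, then $H=H(r)$. For the assignment in Lemma \ref{Lem4.1} we have $\Phi=1$.

{\rm (ii)} Choose $M_j=\pm m_{g_j}$ with $M_j\eq c_j\pmod r$. Let $p$ divide $G_k=\Psi_{\ell_k}(\tau_r)/\Psi_{\ell_k}(A)$, and let $w=\ord_pG_k=h+\ord_pr$. Then
\begin{equation}\label{4.7}
\ord_pf(t)\gs(\da_k+1)w\iff\ord_pf_k(M_1-c_1,\ldots,M_\nu-c_\nu)+\da_kh\gs(\da_k+1)w.
\end{equation}
\end{theorem}

\begin{proof}
In both parts $p>C$, by (L2).

(i) Here $\omega^H=-1$. If $x\eq x'\pmod H$, then $\al^x=\pm\al^{x'}\exp((x-x')\eta)$ with $(x-x')\eta=O(p^w)$. The sign does not matter, as all exponents are even. We expand each factor of (\ref{4.2}) by (\ref{2.3}). As in Lemma \ref{Lem4.1}, the leading factors multiply to $\rho_H$.

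The masks contribute nothing to first order, by Theorem \ref{Th4.3}(iv), flatness, and (\ref{4.1}) with $\theta=1$. Neither do the blocks (B3), as $E$ is flat at $0$ and $A_3$. Each block (B1) or (B2) is made up of weighted sums over four numbers $Z+NsH$ with a common $Z$ (we may insert the trivial factor with $x=x_0$). These contribute nothing, by (\ref{3.1}). The extra summands contribute
$$\sigma NH\eta\,\big((\vp_1+\vp_2)^{(1)}(\al^{Z_+})-(\vp_1+\vp_2)^{(1)}(\al^{Z_-})\big)=\sigma\Phi\sqrt D\,\eta.$$
This proves (\ref{4.6}).

The numerator of $\Phi-1$ is at most a fixed multiple of $H\al^{2N|r|}\ls H\al^{H/4}$ in absolute value, so it is less than $W_H^*$. Thus $\Phi\eq1\pmod{W_H^*}$ forces $\Phi=1$. If $Z_+$ and $Z_-$ had opposite signs, then $|\Phi|$ would be at least a fixed positive multiple of $H>C$. So they have the same sign, and
$$\Big|\frac{u_{Z_+}}{\tau_{Z_+}}-\frac{u_{Z_-}}{\tau_{Z_-}}\Big|=\frac{u_2}{\tau_{Nr+1}\tau_{Nr-1}}.$$
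Hence $H=H(r)$. The same formula gives the last assertion.

(ii) Here $\theta=\omega^r$ has order $\ell_k$. If $x\eq c\pmod r$, then
$$\al^x=\al^c\theta^{(x-c)/r}\exp((x-c)\eta),\qquad(x-c)\eta=O(p^w).$$
We expand to second order. Since $\ell_k\mid N$, we have $\al^{Nr}=\exp(Nr\eta)$. So the product over a frame (F3) is $1+O(p^{3w})$, by (\ref{3.1}) for $\mathcal K$. By Theorem \ref{Th4.3}, every other term is congruent modulo $r$ to an element of $\pm\mathcal C$ at which its shape is flat. The same is true of the masks, except for the part $\sigma J_j$ of the shape of $m_{g_j}$. Since $M_j$ is rough and $\ell_k\mid c_j$, the root of unity $\theta^{(M_j-c_j)/r}$ has order $\ell_k$. Now (\ref{4.1}) yields
$$t=\rho\exp\big(\sigma(\sqrt D\,\eta)^{\da_k}f_k(M_1-c_1,\ldots,M_\nu-c_\nu)+O(p^{3w})\big)$$
for some root $\rho$ of $f$. As $p>C$, the root $\rho$ is a unit and $\ord_pf(t)=\ord_p(t-\rho)$. This proves (\ref{4.7}).
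\end{proof}

\section{Working with two Pell equations}

Number the registers and the masks as $d_1,\ldots,d_I$, with $d_1=y_0$ and $d_2=H$. Then (\ref{4.2}) takes the form
\begin{equation}\label{5.1}
t=\prod_{i,\la}T_\la(\tau_{d_i})^{k(i,\la)}
\end{equation}
with fixed integers $k(i,\la)$. Let $\Omega=\prod_{i,\la}T_\la^{|k(i,\la)|}$, so that $\Omega(\pm1)=1$. Write $\rho_d=\rho_d'/\rho_d''$ in lowest terms, and put
$$\Theta(X)=(A+1)(X-1)\Omega(X)\prod_{k=1}^\mu\Psi_{\ell_k}(X),\qquad M=\sigma\rho_H'(A+1)\Theta(-1)\ne0.$$
These are the last fixed quantities, and we now choose $C$. By (L4), take primes $p_0$ and $p_1$ modulo which $\al$ has order $C!$ and $\Pi$ respectively.

Our unknowns are $X_1,Y_1,X_2,Y_2,c$, subject to
\begin{gather}
X_1\eq A\pmod{3p_0M},\qquad c\eq1\pmod3,\label{5.2}\\
X_1^2-DY_1^2=1,\qquad X_2^2-(B^2-1)Y_2^2=1,\label{5.3}
\end{gather}
where
\begin{equation}\label{5.4}
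R_d=\rho_d''c-\rho_d'\Omega(X_1),\qquad B=A-\frac{A-X_1}M\,\Theta(X_1)R_H.
\end{equation}
Put $R=\Omega(X_1)^{\deg f}f(c/\Omega(X_1))$, and
$$P_i=X_2T_{iC!}(B)-(B^2-1)Y_2S_{iC!}(B)\qquad(1\ls i\ls I).$$
Consider the following conditions:
\begin{gather}
X_1\eq\tau_2\pmod{p_1},\qquad X_2\eq A\pmod{3p_0},\label{5.5}\\
|c|=\Omega(X_1)\prod_{i,\la}\gcd\big(T_\la(X_1),T_\la(P_i)\big)^{k(i,\la)},\label{5.6}\\
W_\Pi\mid R_\Pi,\qquad\gcd(X_1-1,P_i-1)\mid(A-1)R_{d_i}^2\quad\text{for each register }d_i,\label{5.7}\\
\gcd\big(\Psi_{\ell_k}(X_1),\Psi_{\ell_k}(P_1)\big)^{\da_k+1}\mid\Psi_{\ell_k}(A)^{\da_k+1}R\qquad(1\ls k\ls\mu),\label{5.8}\\
\gcd\big(X_1+1,P_2+1,(A+1)R_H\big)^4\mid(A+1)^3\gcd(X_1+1,P_2+1).\label{5.9}
\end{gather}

\begin{theorem}\label{Th5.1}
We have $a\in\mathcal A$ if and only if {\rm (\ref{5.2})--(\ref{5.9})} have an integer solution. If there is a solution, then there is one with $Y_2\eq1\pmod3$.
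\end{theorem}

\begin{proof}
{\it The meaning of the conditions.} Assume (\ref{5.2})--(\ref{5.5}). Then $B\eq A\pmod{3p_0\Theta(X_1)}$, so $|B|\gs2$. The congruences modulo $3$ fix the signs of $X_1$ and $X_2$, so that
$$X_1=\tau_e,\qquad(X_2,Y_2)=(T_n(B),S_n(B)),\qquad P_i=T_{n_i}(B)\ \text{ with }n_i=n-iC!,$$
for some integers $e>0$ and $n$. The congruences modulo $p_0$ and $p_1$ give $e\eq\pm1$ and $n\eq\pm1\pmod{C!}$, and $e\eq\pm2\pmod\Pi$. Hence the numbers
\begin{equation}\label{5.10}
d_i=\gcd(e,n_i)
\end{equation}
are pairwise coprime, rough and prime to $\Pi$. Let $t$ be given by (\ref{5.1}) for this assignment.

Let $\Psi$ be $X-1$, or one of the $T_\la$ or $\Psi_{\ell_k}$ above. Then $B\eq A\pmod{\Psi(X_1)}$, so $\gcd(\Psi(X_1),\Psi(P_i))=\Psi(\tau_{d_i})$ by (L3). In view of (L1) and $c\eq1\pmod3$, condition (\ref{5.6}) says that $c=\Omega(X_1)t$. Given this, (\ref{5.7}) says that the assignment is consistent, and (\ref{5.8}) says that the left side of (\ref{4.7}) holds for all $k$ and all $p\mid G_k$.

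Since $B\eq A\eq-1\pmod{A+1}$, the number $G=\gcd(X_1+1,P_2+1)/(A+1)$ is an integer. It divides $(W_e^*)^2$, so it is rough. Condition (\ref{5.9}) reads $\gcd(G,R_H)^4\mid G$, that is,
\begin{equation}\label{5.11}
\ord_pG\gs4\ord_pR_H\quad\text{for every prime }p\mid\gcd(G,R_H).
\end{equation}
Assume now (\ref{5.6}) and (\ref{5.7}). If $p\mid\gcd(G,R_H)$, then $B\eq A\pmod p$. So $\omega^e=\omega^{n_2}=-1$, and $p\mid W_H^*$. Conversely, let $p\mid W_H^*$ and $w=h+\ord_pH$. By (\ref{4.6}) we have $\ord_pR_H\gs w$, and therefore $p\mid G$. Thus the primes in (\ref{5.11}) are exactly the prime factors of $W_H^*$.

For such a prime, the root of $X^2-2BX+1$ congruent to $\al$ has the form $\omega\exp\eta'$. We have
\begin{gather}
\ord_pG=2\min\{h+\ord_pe,\ \ord_p\eta'+\ord_pn_2\},\label{5.12}\\
A-B=\sqrt D\,(\eta-\eta')\big(1+O(\eta-\eta')\big).\label{5.13}
\end{gather}
On the other hand, $X_1\eq-1\pmod{p^{2w}}$. So (\ref{5.4}), the definition of $M$, and (\ref{4.6}) give
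\begin{equation}\label{5.14}
A-B=\frac1\sigma\Big(\frac t{\rho_H}-1\Big)+O(p^{2w})=\Phi\sqrt D\,\eta+O(p^{2w}).
\end{equation}

{\it A solution implies $a\in\mathcal A$.} Let $p\mid W_H^*$. By (\ref{5.11}), both entries of the minimum in (\ref{5.12}) are at least $2w$. The first entry shows that $\ord_pe>\ord_pH$. Since $H=\gcd(e,n_2)$, it follows that $\ord_pn_2=\ord_pH$. The second entry now shows that $\ord_p\eta'\gs2h$. Comparing (\ref{5.13}) with (\ref{5.14}), we get $\Phi\eq1\pmod{p^h}$. As $\Phi/H$ is $p$-integral, we have $p\nmid H$ and $w=h$. Thus $\Phi\eq1\pmod{W_H^*}$, and $H=H(r)$ by Theorem \ref{Th4.4}(i).

By Theorem \ref{Th4.3}(v), there are integers $x_j=\pm Z_j-c_j$ with $M_j-c_j\eq x_j\pmod{H'}$, and $G_k^2\mid H'$. From (\ref{4.7}) we obtain $G_k\mid f_k(x_1,\ldots,x_\nu)$. But $f_k(x_1,\ldots,x_\nu)=O(r^4)$ with a fixed implied constant, while $G_k$ grows exponentially with $|r|>C$. So $(x_j)$ is a common zero of the $f_k$.

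By Theorem \ref{Th4.3}(ii), $x_j\eq1-2\ve_j(1+c_j)\pmod\Pi$ with $\ve_j\in\{0,1\}$. For a triple with middle index $j$, the relation $x_{j-1}+x_{j+1}=2x_j$ gives
$$\ve_{j-1}(1+c_{j-1})+\ve_{j+1}(1+c_{j+1})=2\ve_j(1+c_j),$$
since $\Pi>C$. As $c_j=100^jN$, all $\ve_j$ vanish. Hence $x_j\eq1\pmod\Pi$ for all $j$, and $x_j=Z_j-c_j$ for $j\ls6$. All $x_j$ are prime to $6$, so the difference of each triple is also divisible by $6$. The differences are therefore $6\Pi\xi_i$ with $\xi_i\in\Z$, $\xi_1=1$ and $\xi_2=a$. By Lemma \ref{Lem3.1}, $a\in\mathcal A$.

{\it If $a\in\mathcal A$, there is a solution.} Take the assignment $(d_i)$ of Lemma \ref{Lem4.1}. The number $W_H^*$ is rough, and it is prime to $\Pi$ because $\al$ has odd order modulo $\Pi$. The order of $\al$ modulo $3p_0M$ has no prime factor above $C$. So we can choose a positive multiple $e$ of $W_H^*d_1\cdots d_I$ which is congruent to $1$ modulo that order and to $2$ modulo $\Pi$. Choose $n\eq1\pmod{C!}$ such that, for each prime $p\mid e$,
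$$n\eq iC!+p^v\pmod{p^{v+1}}\ \text{ if }v=\ord_pd_i>0,\qquad p\mid n\ \text{ if }p\nmid d_1\cdots d_I.$$
Then (\ref{5.10}) holds. Put $(X_1,Y_1)=(\tau_e,u_e)$ and $c=\Omega(X_1)t$. This $c$ is an integer, since $\tau_{\la d_i}\mid\tau_{\la e}$. Define $B$ by (\ref{5.4}), and put $(X_2,Y_2)=(T_n(B),S_n(B))$. Then (\ref{5.2})--(\ref{5.7}) hold, and $Y_2\eq n\eq1\pmod3$.

Let $p\mid G_k$. The order of $\al$ modulo $p$ is $\ell_kr$, so $p\ne r$ and $w=h$. By Theorem \ref{Th3.2}(i) and the choice of the masks, $f_k(M_1-c_1,\ldots,M_\nu-c_\nu)$ is divisible by $H'$, and hence by $p^{2w}$. So (\ref{4.7}) gives (\ref{5.8}).

Let $p\mid W_H^*$. Since $\Phi=1$, we have $p\nmid H$ and $\ord_pR_H=w=h$. By (\ref{5.13}) and (\ref{5.14}), $\ord_p\eta'\gs2h$. Also $\ord_pe\gs h$. So $\ord_pG\gs4h$ by (\ref{5.12}), and (\ref{5.11}) holds. This gives (\ref{5.9}) and completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{Th1.1} and \ref{Th1.4} and Corollary \ref{Cor1.2}}

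A product of gcds is the gcd of the products, and (\ref{5.6}) amounts to two divisibilities. So (\ref{5.5})--(\ref{5.9}) are a bounded number of conditions of the form
\begin{equation}\label{6.1}
\gcd(\mathcal I)\mid\gcd(\mathcal J),
\end{equation}
where $\mathcal I$ and $\mathcal J$ are finite lists of polynomials. Only their coefficients depend on $a$, and these are computable from $a$. Condition (\ref{6.1}) says that each member of $\mathcal J$ is an integer linear combination of the members of $\mathcal I$, so it expresses the solvability of a linear system. If no $\gcd(\mathcal I)$ vanishes, then several conditions (\ref{6.1}) are together equivalent to the single equation
\begin{equation}\label{6.2}
\prod\gcd(\mathcal I)=\prod\gcd(\mathcal I\cup\mathcal J).
\end{equation}

\begin{proof}[Proof of Theorem \ref{Th1.1} and Corollary \ref{Cor1.2}]
To a solution in Theorem \ref{Th5.1} with $Y_2\eq1\pmod3$ we attach the integers
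$$z_1=Y_2,\qquad z_2=Z(X_1+1),\qquad z_3=ZY_1,\qquad\text{where }Z=X_2+BY_2.$$
Then $z_1\eq z_2\eq1\pmod3$. With $\Delta=z_2^2-Dz_3^2$ we have
\begin{equation}\label{6.3}
\begin{gathered}
X_1=\frac{z_2^2+Dz_3^2}\Delta,\qquad Y_1=\frac{2z_2z_3}\Delta,\qquad Y_2=z_1,\qquad Z=\frac\Delta{2z_2},\\
B=\frac{Y_2^2+Z^2-1}{2Y_2Z},\qquad X_2=Z-BY_2.
\end{gathered}
\end{equation}
Conversely, let $z_1\eq z_2\eq1\pmod3$. As $D$ is not a square, (\ref{6.3}) defines rational numbers, and they satisfy (\ref{5.3}). We require these numbers to be integers, and $X_1$ to satisfy the congruences in (\ref{5.2}) and (\ref{5.5}). Then $|X_1|\gs2$ and $X_1\ne A$, so (\ref{5.4}) can be solved for $c$ as a rational function of $z_1,z_2,z_3$. Finally we require that $c$ be an integer congruent to $1$ modulo $3$, and that (\ref{5.5})--(\ref{5.9}) hold.

Each requirement has the form (\ref{6.1}) with rational functions of $z_1,z_2,z_3$ as entries, and the earlier requirements ensure that the denominators do not vanish. Multiplying through by a common denominator, we get conditions (\ref{6.1}) with entries in $\Z[z_1,z_2,z_3]$. By Theorem \ref{Th5.1}, they can all be satisfied exactly when $a\in\mathcal A$. Writing them as one linear system proves Theorem \ref{Th1.1}, and Corollary \ref{Cor1.2}(i) follows.

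When all the conditions hold, no $\gcd(\mathcal I)$ vanishes. Indeed, before the denominators are cleared, each $\mathcal I$ contains a product of nonzero constants and of factors $c$, $X_1\pm1$, $T_\la(X_1)$ and $\Psi_{\ell_k}(X_1)$. So the conditions are equivalent to (\ref{6.2}) with both sides nonzero. This proves Corollary \ref{Cor1.2}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1.4}]
Substitute $X_1=A+3p_0Mx$ and $c=1+3y$. Then (\ref{5.3}) defines a closed subscheme $V_a$ of $\mathbb A^5_\Z$, with coordinates $x,y,Y_1,X_2,Y_2$. Its generic fibre is smooth over the product of a smooth conic and a line, and the general fibre of this map is a geometrically irreducible conic. So it is a smooth threefold, and it is rational by (\ref{6.3}).

At every point of $V_a(\Z)$ we have $|X_1|\gs2$ and $c\ne0$, so no $\gcd(\mathcal I)$ vanishes. Hence (\ref{5.5})--(\ref{5.9}) are equivalent there to (\ref{6.2}), which we write as $\gcd(Q_1,\ldots,Q_m)=\gcd(Q'_1,\ldots,Q'_n)$. Let $U$ be the open subset of the generic fibre where not all $Q_i$ vanish. It contains $V_a(\Z)$. Let $\Gamma$ be the closure in $V_a\times\mathbb P^{m+n-1}$ of the graph of the map $(Q_1:\cdots:Q_m:Q_1':\cdots:Q_n')$ on $U$. Then $\Gamma(\Z)=V_a(\Z)$.

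Remove from $\Gamma$ the closed set where the first $m$ homogeneous coordinates vanish, and the closed set where the last $n$ vanish. A $\Z$-point survives exactly when $\gcd(Q_i)$ and $\gcd(Q'_j)$ both equal the gcd of all $m+n$ numbers, that is, when (\ref{6.2}) holds. By Theorem \ref{Th5.1}, the resulting quasi-projective scheme has a $\Z$-point if and only if $a\in\mathcal A$.

Finally, resolve the singularities of its generic fibre by blowing up centres disjoint from $U$, which can be done algorithmically \cite{BM}, and blow up the closures of these centres over $\Z$. The blow-ups are projective and are isomorphisms over $U$, so the set of $\Z$-points does not change. The result is the desired scheme $\mathcal X_a$.
\end{proof}

\end{document}
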